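\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bG}{\mathbf G}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{TheoremIntro}{Theorem}
\newtheorem{CorollaryIntro}[TheoremIntro]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}{Question}

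\title[Commensurated subgroups of $\widetilde A_r$-lattices]{Commensurated subgroups of lattices in buildings of type $\widetilde A_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice in $\PGL_n(D)$, where $n\geq 3$ and $D$ is a division algebra over a non-archimedean local field, or a cocompact lattice in an arbitrary, possibly exotic, building of type $\widetilde A_2$. We prove that every commensurated subgroup of $\Gamma$ is finite or has finite index. This solves the Margulis--Zimmer problem for these lattices in positive characteristic, as well as its analogue for the non-linear lattices in $\widetilde A_2$-buildings. More generally, in any group lying between $\Gamma$ and its commensurator, every unbounded commensurated subgroup virtually contains $\Gamma$. As an application we describe the commensurated subgroups of a family of anisotropic $S$-arithmetic groups over global function fields.
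\end{abstract}

\maketitle

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is commensurated if it is commensurable with each of its conjugates. Normal subgroups have this property, and so do vertex stabilizers of actions on connected locally finite graphs. Margulis' normal subgroup theorem asserts that a normal subgroup of an irreducible lattice of higher rank is finite or has finite index \cite[Chap.~IV]{Margulis}. In the late 1970s Margulis and Zimmer asked for the corresponding description of commensurated subgroups. In the formulation of Shalom--Willis \cite{SW}, valid over any global field, the problem is whether every infinite commensurated subgroup of an $S$-arithmetic group of higher rank is $S'$-arithmetic for some $S'\subseteq S$. For a lattice in a simple group, the expected conclusion is the same as for normal subgroups.

Venkataramana gave a positive answer for arithmetic groups of $\mathbb Q$-rank at least two \cite{Venky}. Shalom--Willis treated Chevalley groups over number fields, with some exceptions in rank one \cite{SW}. Recently Shalom--Venkataramana--Willis settled the case of all non-cocompact irreducible lattices in real semisimple groups of higher rank, and of the groups $\bG(\mathcal O)$ with $\bG$ a Chevalley group of rank at least two over a function field \cite{SVW}. These arguments rely on unipotent subgroups of the lattice, and do not apply to anisotropic groups.

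The problem also makes sense beyond linear groups. There are buildings of type $\widetilde A_2$ that admit cocompact lattices but do not come from an algebraic group \cite{CMSZ}. Bader--Caprace--L\'ecureux showed that lattices in these exotic buildings have no infinite linear quotient \cite{BCL}. The normal subgroup theorem was established for them by Bader--Furman--L\'ecureux \cite{BFL}, and then for all irreducible two-dimensional Euclidean buildings by L\'ecureux--Witzel \cite{LW}.

Throughout the paper, $X$ is a locally finite thick building of type $\widetilde A_r$ with $r\geq 2$. If $r\geq 3$, then by Tits' classification $X$ is the building of $\PGL_{r+1}(D)$ for a finite-dimensional division algebra $D$ over a non-archimedean local field. An \textbf{$\widetilde A_r$-lattice} is a discrete subgroup of $\Aut(X)$ acting cocompactly on $X$, which for $r\geq 3$ is required to lie in $\PGL_{r+1}(D)$.

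\begin{Question}\label{question}
Can an $\widetilde A_r$-lattice have a commensurated subgroup that is infinite and of infinite index?
\end{Question}

We are mainly interested in positive characteristic and in exotic buildings, where to our knowledge no case of Question~\ref{question} had been decided.

\bigskip

\textbf{Results.} Our first theorem answers the question.

\begin{TheoremIntro}\label{thm-main}
Every commensurated subgroup of an $\widetilde A_r$-lattice is finite or has finite index.
\end{TheoremIntro}

It has the following consequence for totally disconnected locally compact (tdlc) groups.

\begin{CorollaryIntro}\label{cor-tdlc}
Let $\Gamma$ be an $\widetilde A_r$-lattice. A homomorphism from $\Gamma$ to a tdlc group either has finite kernel and discrete image, or has relatively compact image. An action of $\Gamma$ on a connected locally finite graph either is proper or has finite orbits.
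\end{CorollaryIntro}

Theorem~\ref{thm-main} is the case $C=\Gamma$ of a statement about commensurators.

\begin{TheoremIntro}\label{thm-comm}
Let $\Gamma$ be an $\widetilde A_r$-lattice, let $\Gamma\leq C\leq\Comm_{\Aut(X)}(\Gamma)$, and let $\Lambda$ be a commensurated subgroup of $C$. Then either $\Lambda$ has bounded orbits in $X$, or $\Lambda$ contains a finite index subgroup of $\Gamma$.
\end{TheoremIntro}

This allows us to treat several places at once.

\begin{TheoremIntro}\label{thm-arith}
Let $k$ be a global function field and $\bG$ an anisotropic, simply connected, absolutely almost simple $k$-group. Let $S$ be a finite non-empty set of places such that for each $v\in S$, the group $\bG(k_v)$ is compact or $\bG$ is $k_v$-isomorphic to $\SL_n(D_v)$ with $D_v$ a division algebra and $n\geq 3$. Then every infinite commensurated subgroup of an $S$-arithmetic subgroup of $\bG(k)$ is $S'$-arithmetic for some $S'\subseteq S$.
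\end{TheoremIntro}

For the norm one group of a division algebra of odd prime degree over $k$, the assumption holds for every finite $S$. We do not settle the whole problem over function fields: rank one factors, other local types and non-uniform lattices are not treated here.

\medskip

As in \cite{SW}, the aim is to show that $\Gamma$ normalizes a subgroup commensurable with $\Lambda$, and then to apply the normal subgroup theorem. In related work, Le Boudec--Reid \cite{LBR} study a finitely generated commensurated subgroup through the discrete residual of its open envelope in a Schlichting completion. This closed subgroup is insensitive to passing to finite index, so the commensurator normalizes it, and when it is trivial there are invariant compact open subgroups.

Our construction has similar features. To a panel $x$ at infinity of $X$ we attach a closed subgroup $R_x$ of the completion of $C$ with respect to $\Lambda$. It only depends on commensurability data, so the map $x\mapsto R_x$ is equivariant under all of $C$. The Haar measures of the groups $R_x$ then give rise to a real function on the boundary. If $\Gamma$ normalizes no subgroup commensurable with $\Lambda$, we bound the tail of this function from above, using a sharp spectral estimate along panel trees. The action of an unbounded $\Lambda$ forces a strictly heavier tail.

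Several ingredients have antecedents. The groups $R_x$ are analogues along rays of the contraction groups and the groups $V_{--}$ of \cite{Willis,BW}. Trivializing a cocycle by means of a commuting operator goes back to Katok--Spatzier \cite{KS}. For Bruhat--Tits buildings the spectral estimate is a standard consequence of the representation theory of $\GL_2\ltimes D^2$ (compare \cite{Oh}), and related averaging operators on exotic buildings appear in \cite{LSW}. The division into a case of zero exponents, handled by property (T), and a case of positive exponents recalls \cite{BFH}.

\bigskip

\noindent\textbf{Organization.} Section~\ref{sec-prelim} collects known facts. The groups $R_x$ are constructed in Section~\ref{sec-residual}, and the spectral estimate is proved in Section~\ref{sec-spectral}. Section~\ref{sec-proof} contains the proof of Theorem~\ref{thm-comm}, from which the other statements are deduced in Section~\ref{sec-appl}.

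\bigskip

\noindent\textbf{Notation.} Each panel of $X$ lies in $q+1$ chambers, and logarithms are taken in base $q$. We fix a vertex $o$.

\section{Preliminaries}\label{sec-prelim}

\subsection{On the boundary of $X$}

Consider the root system $A_r$, with simple roots $\alpha_j$, simple coroots $\alpha_j^\vee$ and fundamental coweights $\omega_j$. Let $P$ be the coweight lattice, $P^+$ the set of dominant coweights, $\fa=P\otimes\mathbb R$, and $2\rho$ the sum of the positive roots.

Let $V$ be the vertex set of $X$, and $\sigma:V\times V\to P^+$ the vector distance. Let $\Omega$ be the compact space of chambers at infinity. For $z\in V$, $\xi\in\Omega$ and $\mu\in P^+$, let $z+_\xi\mu$, or simply $z+\mu$, be the vertex at vector distance $\mu$ from $z$ in the sector from $z$ to $\xi$. The Busemann cocycle $h(z,z';\xi)\in P$ is additive in $(z,z')$ and satisfies $h(z,z+\mu;\xi)=\mu$. The following facts are standard; see \cite{Parkinson}, and \cite{BCL} for panel trees.

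\begin{enumerate}
\item[(B1)] The spheres $\{z':\sigma(z,z')=\mu\}$ and $\{z':\sigma(z',z)=\mu\}$ have the same cardinality. It is independent of $z$, and lies between $q^{2\rho(\mu)}$ and $L_0q^{2\rho(\mu)}$ for a constant $L_0$. The number of $z''$ with prescribed $\sigma(z,z'')$ and $\sigma(z'',z')$ depends only on $\sigma(z,z')$.
\item[(B2)] There are probability measures $\nu_z$ on $\Omega$ under which each $z+\mu$ is uniformly distributed on its sphere. One has $\frac{d\nu_{z'}}{d\nu_z}(\xi)=q^{2\rho(h(z,z';\xi))}$.
\item[(B3)] Given $z'$ and $\xi$, exactly $q^{2\rho(\mu)}$ vertices $z$ satisfy $z+_\xi\mu=z'$.
\item[(B4)] Let $\Omega_i$ be the space of panels at infinity of cotype $i$, and let $x\in\Omega_i$ be a face of $\xi$. The chambers containing $x$ are the ends of a $(q+1)$-regular tree, onto which $V$ projects. If $a\in P^+$ and $\alpha_i(a)=0$, then $z+a$ depends only on $(z,x)$, and has the same projection as $z$. The vertex $z+\omega_i$ projects to the neighbour in the direction of $\xi$. Given $x$, the conditional measure of $\nu_z$ is the visual measure of the tree at the projection of $z$. The images of the measures $\nu_z$ in $\Omega_i$, denoted in the same way, satisfy
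\[
\frac{d\nu_{z'}}{d\nu_z}(x)=q^{\beta_i(h(z,z';\xi))},\qquad\text{where }\beta_i=2\rho-\alpha_i .
\]
\end{enumerate}
Once $i$ is fixed, $x$ always denotes the face of $\xi$ in $\Omega_i$.

An automorphism of $X$ with bounded displacement is trivial. Indeed it fixes the boundary, hence stabilizes every apartment, and each vertex is an intersection of apartments.

\subsection{On lattices}

\begin{Theorem}\label{thm-known}
Let $\Gamma$ be an $\widetilde A_r$-lattice. Then:
\begin{enumerate}
\item $\Gamma$ has property (T);
\item every normal subgroup of $\Gamma$ is finite or has finite index;
\item if $\Gamma$ preserves types, it acts ergodically on $(\Omega,\nu_o)$.
\end{enumerate}
\end{Theorem}

For $r\geq 3$ these are theorems of Kazhdan, Margulis and Howe--Moore \cite{Margulis,HM}. For $r=2$, see \cite{Pansu,Zuk} for (1) and \cite{BFL} for (2), while (3) follows from the ergodicity of the Cartan flow \cite{BCL}.

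In proving Theorem~\ref{thm-comm} we may pass to finite index subgroups. So \emph{until the end of Section~\ref{sec-proof}, $\Gamma$, $C$ and $\Lambda$ are as in Theorem~\ref{thm-comm}, and $C$ preserves types.}

Let $\cX=\Gamma\backslash(V\times\Omega)$ and $\cX_i=\Gamma\backslash(V\times\Omega_i)$. We give both spaces the probability measure $m$ proportional to $\sum_{z\in\Gamma\backslash V}|\Gamma_z|^{-1}\nu_z$, and regard functions on them as $\Gamma$-invariant functions on $V\times\Omega$. By (B2) and (B3), the maps $(z,\xi)\mapsto(z+\mu,\xi)$ preserve $m$. They induce isometries $S_\mu$ of $L^2(\cX)$, with $S_\mu S_{\mu'}=S_{\mu+\mu'}$.

Let $\cT\subseteq L^2(\cX)$ be the space of functions that depend only on the type of $z$. The $r+1$ types are permuted cyclically by $S_{\omega_1}$, so each has mass $1/(r+1)$. The operators $S_\mu$ preserve $\cT$ and $\cT^\perp$.

\subsection{Completions}

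The Schlichting completion $Q=C/\!\!/\Lambda$ is the closure of the image of $C$ in $\mathrm{Sym}(C/\Lambda)$. It is a tdlc group, and comes with a homomorphism $\tau:C\to Q$ and a compact open subgroup $U$ such that $\tau^{-1}(U)=\Lambda$ \cite[\S3]{SW}. An element of $C$ centralizing a finite index subgroup of $\Gamma$ has bounded displacement, so $C$ embeds in the abstract commensurator of $\Gamma$. Thus $C$ is countable and $Q$ is second countable. For $g\in C$ and $H\leq Q$ we write ${}^gH=\tau(g)H\tau(g)^{-1}$.

We need the following result of Schlichting and Bergman--Lenstra.

\begin{Theorem}[\cite{Schlichting,BL}]\label{thm-Sch}
Let a group $\Gamma$ act by automorphisms on a group $Q$, and let $W\leq Q$. If the indices $[W:W\cap\gamma(W)]$, $\gamma\in\Gamma$, are bounded, then some subgroup commensurable with $W$ is $\Gamma$-invariant.
\end{Theorem}

\section{A residual subgroup for points at infinity}\label{sec-residual}

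\subsection{The drift}

A family $(W_z)_{z\in V}$ of compact open subgroups of $Q$ is \textbf{equivariant} if $W_{\gamma z}={}^\gamma W_z$ for all $\gamma\in\Gamma$. It is \textbf{admissible} if this holds for all $\gamma$ in some finite index subgroup of $\Gamma$. Since $\Gamma$ acts on $V$ with finite stabilizers and finitely many orbits, there is a decreasing sequence of equivariant families such that every admissible family contains one of them termwise.

Fix an equivariant family $(U_z)$, and set
\[
\Delta(z,z')=\log\,[U_{z'}:U_z\cap U_{z'}].
\]
This function is $\Gamma$-invariant and satisfies the triangle inequality, so it is at most a constant times the distance in $X$. Another choice of equivariant family changes it by a bounded amount.

For $\mu\in P^+$ let $\overline\Delta(\mu)=\int\Delta(z,z+\mu)\,dm$. This is the mean of $\Delta$ over the pairs at vector distance $\mu$. Extend $\overline\Delta$ to a Weyl invariant function on $P$. Given $\mu,\mu'\in P$, take a triangle in an apartment with sides $\mu$, $\mu'$ and $\mu+\mu'$, and average over all triples of vertices with the same three vector distances. By (B1) each of the three pairs is then uniformly distributed, whence $\overline\Delta(\mu+\mu')\leq\overline\Delta(\mu)+\overline\Delta(\mu')$. Therefore
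\[
c(\mu)=\lim_{n\to\infty}\overline\Delta(n\mu)/n
\]
extends to a non-negative, sublinear, Weyl invariant function on $\fa$. We call it the \textbf{drift}.

\begin{Proposition}\label{prop-zero}
If $c=0$, then $\Gamma$ normalizes a subgroup of $C$ commensurable with $\Lambda$.
\end{Proposition}

\begin{proof}
By property (T), $\Gamma$ has finite abelianization. So its conjugation action on $Q$ preserves the Haar measure, and defines a unitary representation on $L^2(Q)$. Consider the Hilbert space of equivariant maps $V\to L^2(Q)$, where the norm is computed on $\Gamma\backslash V$. Let $\mathcal M\geq 0$ be the operator on this space given by the lazy simple random walk $(Z_n)$ on $V$, and let $f(z)=1_{U_z}$. With $v=\min_z\vol(U_z)$, Jensen's inequality gives
\[
\langle\mathcal M^nf,f\rangle=\mathbb E\,\vol(U_{Z_0}\cap U_{Z_n})\geq v\,q^{-\mathbb E\,\Delta(Z_0,Z_n)}.
\]
By (B1), the pair $(Z_0,Z_n)$ is uniformly distributed given its vector distance. Since $c=0$, it follows that $\mathbb E\,\Delta(Z_0,Z_n)=o(n)$, and so $\|\mathcal M\|=1$. Thus there are equivariant maps of norm one that are almost constant along edges. Their values at $o$ are almost invariant vectors, so $L^2(Q)$ contains a $\Gamma$-invariant unit vector $u$.

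The set of $g\in Q$ such that $|\langle u(g^{-1}\,\cdot),u\rangle|\geq 1/2$ is a compact $\Gamma$-invariant identity neighbourhood. Let $W$ be a compact open subgroup contained in it. All the groups ${}^\gamma W$ lie in one finite union of cosets of $W$, so Theorem~\ref{thm-Sch} applies. The preimage in $C$ of the resulting subgroup is as required.
\end{proof}

\subsection{The groups $R_x$}

Fix $i$ and a non-zero $a\in P^+$ with $\alpha_i(a)=0$.

\begin{Definition}
For $x\in\Omega_i$ and $z\in V$, set
\[
R_x=\bigcap_{(W_z)}\ \overline{\bigcup_{k\geq 0}\ \bigcap_{n\geq k}W_{z+na}},
\]
where the first intersection runs over all admissible families.
\end{Definition}

This closed subgroup lies in every open subgroup of $Q$ normalized by $\Gamma$. In the notation of \cite{LBR}, it is therefore contained in $\mathrm{Res}_Q(\tau(\Gamma))$. The next lemma plays the role of \cite[Lemma 2.2]{LBR}.

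\begin{Lemma}\label{lem-canonical}
The group $R_x$ does not depend on $z$, and $R_{gx}={}^gR_x$ for every $g\in C$.
\end{Lemma}

\begin{proof}
The distance between $z+na$ and $z'+na$ is bounded by some $d$. If $(W_z)$ is admissible, so is the family obtained by intersecting it over balls of radius $d$. This proves the first assertion. The second holds because the family $({}^gW_{g^{-1}z})$ is admissible as well.
\end{proof}

For a closed subgroup $H$ and compact open subgroups $W,W'$ of $Q$, write
\[
[W':W]_H=\log\frac{\vol_H(H\cap W')}{\vol_H(H\cap W)},
\]
where $\vol_H$ is a left Haar measure on $H$. This number is determined by which of the finitely many cosets of $W\cap W'$ in $W\cup W'$ meet $H$. These cosets are compact and open. So $[W':W]_H$ passes to the limit along decreasing intersections of subgroups $H$, and along closures of increasing unions. In particular
\[
F(z,z';x)=[U_{z'}:U_z]_{R_x}
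\]
is a Borel function of $x$. It is $\Gamma$-invariant and additive in $(z,z')$, and
\begin{equation}\label{eq-F-Delta}
-\Delta(z',z)\leq F(z,z';x)\leq\Delta(z,z').
\end{equation}
On average the upper bound is asymptotically attained along the ray.

\begin{Proposition}\label{prop-growth}
One has $\int F(z,z+a;x)\,dm=c(a)$.
\end{Proposition}

\begin{proof}
Take an equivariant family $(W_z)$. Write $W_n=W_{z+na}$, and $W_J=\bigcap_{n\in J}W_n$ for a set $J$ of non-negative integers. Let $H$ be the closure of $\bigcup_kW_{[k,\infty)}$. It is unchanged if $z$ is replaced by $z+a$. For $I$ finite and $J$ non-empty, set
\[
\iota(I\mid J)=\log\,[W_J:W_{I\cup J}].
\]
This quantity decreases as $J$ grows, and $\iota(I\cup I'\mid J)=\iota(I\mid J)+\iota(I'\mid I\cup J)$. Its integral $\bar\iota(I\mid J)$ is unchanged when $I$ and $J$ are shifted together.

Let $b_k=\bar\iota(0\mid[k,\infty))$. We have
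\[
[W_1:W_0]_{W_{[k,\infty)}}=\iota(0\mid[k,\infty))-\iota(1\mid[k,\infty)).
\]
Hence, by bounded convergence,
\[
\int[W_1:W_0]_H\,dm=\lim_k\,(b_k-b_{k-1})=\lim_k\,b_k/k .
\]
The two properties of $\iota$ give
\begin{align*}
0\leq\bar\iota(0\mid k)-b_k&\leq\bar\iota([0,k)\mid k)-\bar\iota([0,k)\mid[k,\infty))\\
&=\sum_{n=1}^k\bigl(\bar\iota(0\mid[1,n])-\bar\iota(0\mid[1,\infty))\bigr).
\end{align*}
The terms of the last sum tend to zero, so the sum is $o(k)$. Since $\bar\iota(0\mid k)=\overline\Delta(ka)+O(1)$, we obtain $\int[W_1:W_0]_H\,dm=c(a)$.

The difference $[U_{z+a}:U_z]_H-[W_1:W_0]_H$ equals $S_au-u$ for the bounded function $u=[U_z:W_z]_H$. So $[U_{z+a}:U_z]_H$ also has integral $c(a)$. Now let $(W_z)$ run through a decreasing cofinal sequence of equivariant families. Then $H$ decreases to $R_x$, and bounded convergence concludes the proof.
\end{proof}

\section{Averaging along panel trees}\label{sec-spectral}

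Fix $i$, and let $E:L^2(\cX)\to L^2(\cX_i)$ be the conditional expectation. For $t\geq 1$, let $A_t$ be the restriction of $ES_{t\omega_i}$ to $L^2(\cX_i)$. By (B4), if $\alpha_i(a)=0$ then $S_a$ commutes with $E$, and hence with $A_t$. Set
\[
\Xi(t)=q^{-t/2}\Bigl(1+t\,\frac{q-1}{q+1}\Bigr).
\]
This is the Harish-Chandra function of the $(q+1)$-regular tree. Note that $\Xi(1)<1$.

\begin{Proposition}\label{prop-spectral}
\leavevmode
\begin{enumerate}
\item The norm of $A_t$ on $L^2(\cX_i)\cap\cT^\perp$ is at most $\Xi(t)$.
\item Let $a\in P^+$ be non-zero, with $\alpha_i(a)=0$. If $u\in L^2(\cX)$ depends only on $(z,x,z+\omega_i)$ and $S_au=u$, then $u\in\cT$.
\end{enumerate}
\end{Proposition}

The exponent $1/2$ in $\Xi$ is essential for us: an arbitrary spectral gap would not suffice.

\subsection{Bruhat--Tits buildings}

\begin{proof}[Proof of Proposition~\ref{prop-spectral} for $r\geq 3$]
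The group $G=\PGL_{r+1}(D)$ acts transitively on $V\times\Omega$, with compact stabilizer $B$. Thus $L^2(\cX)$ is the space of $B$-invariant vectors for the representation $\pi$ of $G$ on $L^2(\Gamma\backslash G)$, and $S_\mu=\pi(a_\mu)$ for a diagonal matrix $a_\mu$. Let $\cH$ be the orthogonal complement of the $\SL_{r+1}(D)$-invariant vectors. As $\SL_{r+1}(D)$ is transitive on the pairs $(z,\xi)$ with $z$ of a given type, $\cT^\perp$ is contained in $\cH$. By the Howe--Moore theorem \cite{HM}, the matrix coefficients of $\cH$ vanish at infinity. This gives (2).

Let $G_i\cong\GL_2(D)$ be the block in rows and columns $i,i+1$. It acts in the standard way on a unipotent subgroup $N\cong D^2$, which has no non-zero invariant vector in $\cH$. The action of $G_i$ on the non-trivial characters of $N$ is transitive, with amenable stabilizer $D\rtimes D^\times$. By Mackey's imprimitivity theorem, the representation of $G_i$ on $\cH$ is induced from an amenable subgroup, and so is tempered. Its coefficients between $\GL_2(\mathcal O_D)$-invariant unit vectors are therefore bounded by the Harish-Chandra function \cite{CHH}.

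Elements of $L^2(\cX_i)$ are $\GL_2(\mathcal O_D)$-invariant. Moreover $a_{t\omega_i}=gg'$, where $g'$ centralizes $G_i$, and $g\in G_i$ moves the base vertex of the tree a distance $t$. For $u,u'\in L^2(\cX_i)\cap\cT^\perp$ we obtain
\[
|\langle A_tu,u'\rangle|=|\langle\pi(g)\pi(g')u,u'\rangle|\leq\Xi(t)\|u\|\|u'\|.\qedhere
\]
\end{proof}

\subsection{Buildings of dimension two}

Let $r=2$. After relabelling the types we may assume $i=2$, so that $x$ is a vertex at infinity. Write $S=S_{\omega_1}$ and $z_n=z+n\omega_1$. The link of $z$ is a projective plane, whose points and lines are the vertices at vector distance $\omega_1$ and $\omega_2$ from $z$.

Let $\ell$ be a line at $z$ through the point $z_1$, and let $\ell_n=\ell+n\omega_1$. The rays $(z_n)$ and $(\ell_n)$ bound a flat strip, tiled by the triangles $(z_n,\ell_n,z_{n+1})$ and $(\ell_n,z_{n+1},\ell_{n+1})$. Given $z$ and $\ell$, each term of the sequence $z_1,\ell_1,z_2,\ell_2,\dots$ determines the previous ones, by convexity.

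Let $n\geq 1$ and condition on $z_n$. Then $z_{n+1}$ is uniformly distributed on an affine plane, namely the set of points at $z_n$ that are not on the line $z_{n-1}$. The line $\ell_n$ joins $z_{n+1}$ to the point at infinity $\ell_{n-1}$ of this plane. The $q+1$ choices of $\ell$ give its $q+1$ points at infinity.

\begin{Lemma}\label{lem-mixing}
If $u\in\cT^\perp$ depends only on $(z,x,z+\omega_2)$, then $S^nu\to 0$ weakly.
\end{Lemma}

\begin{proof}
Take $\ell=z+\omega_2$. The triples $(z_n,z_{n+1},\ell_n)$ form a stationary Markov chain with finitely many states modulo $\Gamma$, and they determine $(z,x,\ell)$. So it is enough to show that the eigenfunctions of this chain with eigenvalue $\zeta$ of modulus one lie in $\cT$. Such a function is multiplied by $\zeta$ along every transition.

A state is a flag $(p,\ell)$ in the link of a vertex $z$. Its predecessors are the triples $(y,z,y\cap\ell)$, where $y$ is a line at $z$ not through $p$. Two flags $(p,\ell)$ and $(p',\ell)$ have a common predecessor: take $y\neq\ell$ through a third point of $\ell$. Two flags $(p,\ell)$ and $(p',\ell')$ with $\ell\neq\ell'$ and $p,p'\neq\ell\cap\ell'$ also have one: take for $y$ a third line through $\ell\cap\ell'$. Hence the eigenfunction depends only on $z$, and is multiplied by $\zeta$ along every edge of vector length $\omega_1$. Going around a triangle gives $\zeta^3=1$, and the function then depends only on the type.
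\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-spectral} for $r=2$]
Assertion (2) follows from Lemma~\ref{lem-mixing}. For (1), set $T_t=(q+1)q^{t-1}A_t$ and $T=T_1$, so that $Tu(z,x)=\sum_{\ell\ni z_1}u(\ell,x)$.

Observe that $z_1$ is a line at $\ell$ through the point $\ell_1$. Conversely, each triple $(\ell,\ell',x)$ with $\ell'$ such a line arises from exactly $q$ vertices $z$, and for these $d\nu_z/d\nu_\ell(x)=q^{-1}$. So for a $\Gamma$-invariant function $f$ we have
\begin{equation}\label{eq-transport}
\int\sum_{\ell\ni z_1}f(\ell,z_1,x)\,dm(z,x)=\int\sum_{\ell'\ni\ell_1}f(\ell,\ell',x)\,dm(\ell,x).
\end{equation}

We first bound $T$. For $n\geq 1$, let $\cK_n(z)\subseteq L^2(\Omega_2,\nu_z)$ be the space of functions of $z_{n+1}$ that have mean zero given $z_n$. Let $\cK_n(z,\ell)$ be the subspace of those that are supported on $\{z_1\in\ell\}$ and depend only on $\ell_n$ there. On an affine plane, the functions of mean zero are the orthogonal sum of $q+1$ subspaces, one for each parallel class. Hence
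\begin{equation}\label{eq-pencils}
\cK_n(z)=\bigoplus_\ell\cK_n(z,\ell)\qquad\text{(orthogonal sum)}.
\end{equation}
Let $\cH_n$ consist of the $u\in L^2(\cX_2)$ with $u(z,\cdot)\in\cK_n(z)$ for all $z$. Let $\cH_0$ be the finite-dimensional space of functions of $(z,z_1)$. Then $L^2(\cX_2)=\bigoplus_{n\geq 0}\cH_n$.

Take $u\in\cH_n$ with $n\geq 1$. Given $z$ and $\ell$, let $u_\ell$ be the restriction of $u(\ell,\cdot)$ to $\{z_1\in\ell\}$, a set on which $\nu_z$ and $\nu_\ell$ are proportional. It is a function of $\ell_{n+1}$ with mean zero given $\ell_n$. Write $u_\ell=u_\ell'+u_\ell''$, where $u_\ell'$ is the conditional expectation given $z_{n+1}$. Then $u_\ell''\in\cK_{n+1}(z,\ell)$, while $u_\ell'$ lies in $\cK_n(z)$ and is orthogonal to $\cK_n(z,\ell)$. Only $q+1$ lines pass through $z_1$, so \eqref{eq-pencils} yields
\[
\Bigl\|\sum_\ell u_\ell''\Bigr\|^2=\sum_\ell\|u_\ell''\|^2,\qquad
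\Bigl\|\sum_\ell u_\ell'\Bigr\|^2\leq q\sum_\ell\|u_\ell'\|^2 .
\]
Seen from the vertex $\ell$, the function $u_\ell'$ is the component of $u(\ell,\cdot)$ in $\cK_n(\ell,z_1)$. So by \eqref{eq-transport} and \eqref{eq-pencils}, the average over $z$ of $\sum_\ell\|u_\ell'\|^2$ is $\|u\|^2$. The average of $\sum_\ell\|u_\ell\|^2$ is $(q+1)\|u\|^2$, so that of $\sum_\ell\|u_\ell''\|^2$ is $q\|u\|^2$. Thus on $\cH_0^\perp$ the operator $T$ is the sum of two operators of norm at most $\sqrt q$, one preserving each $\cH_n$ and one sending $\cH_n$ to $\cH_{n+1}$.

Now let $u\in L^2(\cX_2)\cap\cT^\perp$. We have $\|Tu\|=\|TS^nu\|$, and the component of $S^nu$ in $\cH_0$ tends to zero by Lemma~\ref{lem-mixing}. Hence $\|Tu\|\leq 2\sqrt q\,\|u\|$.

It remains to pass from $T$ to $T_t$. A backtracking pair of steps in the panel tree leads from $z$ to $z_1$. Therefore
\[
T^2=T_2+(q+1)S,\qquad TT_t=T_{t+1}+qST_{t-1}\quad(t\geq 2).
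\]
Also \eqref{eq-transport} gives $\langle Tu,Su'\rangle=\langle u,Tu'\rangle$. Pass to the minimal unitary extension of the isometry $S$ of $L^2(\cX_2)\cap\cT^\perp$. The operators $T_t$ commute with $S$, so they extend with the same norms and relations, and now $T^*=S^{-1}T$. Let $J$ be a square root of $S$ given by Borel functional calculus. Then $J^{-1}T$ is self-adjoint, of norm at most $2\sqrt q$. The relations show that $T_t=J^tp_t(J^{-1}T)$, where $p_t$ is the polynomial expressing the sum over spheres of radius $t$ in the $(q+1)$-regular tree in terms of the adjacency operator. The maximum of $|p_t|$ on $[-2\sqrt q,2\sqrt q]$ is $(q+1)q^{t-1}\Xi(t)$, which proves (1).
\end{proof}

\section{The proof of Theorem~\ref{thm-comm}}\label{sec-proof}

\subsection{The choice of a wall}

\begin{Lemma}\label{lem-wall}
Suppose $c\neq 0$. There are an index $i$ and a number $\theta>0$ with the following property. For every $\eps>0$ there is a non-zero $a\in P^+$ with $\alpha_i(a)=0$ such that, whenever a linear form $\chi$ on $\fa$ satisfies
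\begin{equation}\label{eq-chi}
\chi\leq c\ \text{ on }P^+,\qquad\chi(a)=c(a),\qquad\chi(\alpha_i^\vee)=0,
\end{equation}
one has:
\begin{enumerate}
\item $\chi\geq(\theta-\eps)\beta_i$ on $P^+$;
\item $c(a+\omega_i)\leq\chi(a+\omega_i)+\theta+2\eps$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set $c_1=c$. Given $c_k$, choose $j_k$ among the indices not yet used so as to maximize $c_k(\omega_j)/2\rho(\omega_j)$, and let
\[
c_{k+1}(v)=\lim_{N\to\infty}\bigl(c_k(N\omega_{j_k}+v)-Nc_k(\omega_{j_k})\bigr).
\]
Then $c_{k+1}$ is sublinear, $c_{k+1}\leq c_k$, and $c_{k+1}(v+s\omega_{j_l})=c_{k+1}(v)+s\,c_l(\omega_{j_l})$ for all $l\leq k$ and $s\in\mathbb R$. So $y=c_{r+1}$ is a linear form, $y\leq c$, and $y(\omega_{j_k})=c_k(\omega_{j_k})$. By the choice of the indices, the ratio $y(\omega_{j_k})/2\rho(\omega_{j_k})$ is non-increasing in $k$. Put $i=j_r$ and $\theta=y(\omega_i)/2\rho(\omega_i)$. Then $y(\omega_j)\geq\theta\cdot 2\rho(\omega_j)$ for all $j$.

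The function $c_r$ agrees with $y$ at $\omega_i$, and at $-\omega_j$ for $j\neq i$. Choose positive integers $N_{r-1},\dots,N_1$ large enough, in this order. Then $a=\sum_{k<r}N_k\omega_{j_k}$ satisfies
\begin{equation}\label{eq-approx}
c(a+\omega_i)\leq y(a+\omega_i)+\eps,\qquad c(a-\omega_j)\leq y(a-\omega_j)+\eps\quad(j\neq i).
\end{equation}

We check that $\theta>0$. Let $b=a+\omega_i$. Weyl invariance of $c$ gives $y(b-\alpha_j(b)\alpha_j^\vee)\leq c(b)\leq y(b)+\eps$. As $\alpha_j(b)\geq 1$ and $\eps$ is arbitrary, $y(\alpha_j^\vee)\geq 0$ for all $j$. Moreover $y\neq 0$, since $y(\omega_{j_1})=c(\omega_{j_1})>0$. Now $\omega_i$ is a combination of the $\alpha_j^\vee$ with all coefficients positive, so $y(\omega_i)>0$.

Let $\chi$ satisfy \eqref{eq-chi}. For $j\neq i$, the coweight $a-\omega_j$ is dominant, and \eqref{eq-approx} gives
\[
\chi(\omega_j)\geq c(a)-c(a-\omega_j)\geq y(\omega_j)-\eps\geq\theta\beta_i(\omega_j)-\eps .
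\]
Both $\chi$ and $\beta_i$ vanish on $\alpha_i^\vee=2\omega_i-\omega_{i-1}-\omega_{i+1}$, where $\omega_0=\omega_{r+1}=0$. So the inequality $\chi(\omega_j)\geq\theta\beta_i(\omega_j)-\eps$ holds for $j=i$ too. Since $\beta_i(\omega_j)\geq 1$ for all $j$, we get (1). Finally $y(a)\leq c(a)=\chi(a)$, and $y(\omega_i)=\theta\beta_i(\omega_i)+\theta\leq\chi(\omega_i)+\theta+\eps$. Together with \eqref{eq-approx}, this gives (2).
\end{proof}

\subsection{The modulus of $R_x$}\label{subsec-modulus}

In this subsection we assume $c\neq 0$. We take $i$, $\theta$, $\eps$ and $a$ as in Lemma~\ref{lem-wall}, and form the corresponding groups $R_x$ and function $F$.

\begin{Proposition}\label{prop-cocycle}
There are a linear form $\chi$ satisfying \eqref{eq-chi} and a function $\varphi\in L^2(\cX_i)$ such that, for almost every $\xi$ and all $z,z'\in V$,
\begin{equation}\label{eq-cocycle}
F(z,z';x)=\chi(h(z,z';\xi))+\varphi(z',x)-\varphi(z,x).
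\end{equation}
\end{Proposition}

\begin{proof}
For $\mu\in P^+$ let $f_\mu(z,\xi)=F(z,z+\mu;x)$. These functions are bounded, and $f_{\mu+\mu'}=f_\mu+S_\mu f_{\mu'}$. So $\chi(\mu)=\int f_\mu\,dm$ extends to a linear form, and
\begin{equation}\label{eq-closed}
(S_\mu-1)f_{\mu'}=(S_{\mu'}-1)f_\mu .
\end{equation}
Write $f_\mu=\chi(\mu)+f_\mu^0+f_\mu^1$, with $f_\mu^0\in\cT^\perp$ and $f_\mu^1\in\cT$ of mean zero. Each of the families $f^0$ and $f^1$ satisfies the same two identities as $f$.

The operator $S_{\omega_1}-1$ is invertible on the functions of mean zero in $\cT$. So \eqref{eq-closed} gives $f_\mu^1=(S_\mu-1)\varphi^1$, with $\varphi^1=(S_{\omega_1}-1)^{-1}f^1_{\omega_1}$.

Next, $f_a^0\in L^2(\cX_i)$. Applying $E$ to \eqref{eq-closed} for the pair $(\omega_i,a)$, we find
\[
(A_1-1)f_a^0=(S_a-1)Ef_{\omega_i}^0 .
\]
By Proposition~\ref{prop-spectral}(1) we may set $\varphi^0=(A_1-1)^{-1}Ef^0_{\omega_i}$, and then $f_a^0=(S_a-1)\varphi^0$. It follows from \eqref{eq-closed} that $f^0_{\omega_j}-(S_{\omega_j}-1)\varphi^0$ is $S_a$-invariant for each $j$. This function lies in $\cT^\perp$ and depends only on $(z,x,z+\omega_i)$, so it vanishes by Proposition~\ref{prop-spectral}(2).

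With $\varphi=\varphi^0+\varphi^1$, we have proved \eqref{eq-cocycle} when $z'=z+\omega_j$. The general case follows by additivity, because two sectors pointing to $\xi$ share a subsector.

The inequality $\chi\leq c$ on $P^+$ comes from \eqref{eq-F-Delta}, and $\chi(a)=c(a)$ is Proposition~\ref{prop-growth}. Finally fix $x$, and let $z'$ be one of the $q+1$ possible vertices $z+\omega_i$. As $\xi$ varies among the chambers containing $x$, the coweight $h(z,z';\xi)$ takes the values $\omega_i$ and $\omega_i-\alpha_i^\vee$, each with positive probability. The other terms of \eqref{eq-cocycle} do not change, so $\chi(\alpha_i^\vee)=0$.
\end{proof}

\begin{Proposition}\label{prop-tail}
There is a constant $L_1$ such that $m\{\varphi\geq s\}\leq L_1q^{-s/(\theta+4\eps)}$ for all $s\in\mathbb R$.
\end{Proposition}

\begin{proof}
Let $\mu=a+\omega_i$. By Kingman's theorem, $\Delta(z,z+t\mu)/t$ converges almost everywhere as $t\to\infty$. The limit does not depend on $z$, so by Theorem~\ref{thm-known}(3) it is the constant $c(\mu)$. Call a pair $(z,z')$ with $\sigma(z,z')=t\mu$ \emph{good} if $\Delta(z,z')\leq t(c(\mu)+\eps)$. Given $z'$, the proportion of $z$ forming a good pair tends to $1$. This convergence is uniform in $z'$, since $\Gamma\backslash V$ is finite. By (B1) and (B3), for $t$ large and every $(z',\xi)$, at least half of the vertices $z$ with $z+_\xi t\mu=z'$ form a good pair with $z'$.

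Let $Z_s=\{\varphi\geq s\}\subseteq\cX_i$, and fix $M$ with $m(Z_M)\leq 1/(4r+4)$. For $s$ large, put $t=\lfloor(s-M)/(\theta+3\eps)\rfloor$. Consider the set of $(z,\xi)$ such that $(z+t\mu,x)\in Z_s$ and the pair $(z,z+t\mu)$ is good. By the previous paragraph, it has measure at least $m(Z_s)/2$. On this set, \eqref{eq-cocycle}, \eqref{eq-F-Delta} and Lemma~\ref{lem-wall}(2) give
\[
\varphi(z,x)\geq s+t\chi(\mu)-t(c(\mu)+\eps)\geq s-t(\theta+3\eps)\geq M .
\]
Splitting off the components in $\cT$ and using Proposition~\ref{prop-spectral}(1), we deduce
\begin{align*}
\tfrac12m(Z_s)&\leq\langle S_{t\mu}1_{Z_s},1_{Z_M}\rangle=\langle A_tS_{ta}1_{Z_s},1_{Z_M}\rangle\\
&\leq(r+1)\,m(Z_s)\,m(Z_M)+\Xi(t)\,m(Z_s)^{1/2}.
\end{align*}
Hence $m(Z_s)\leq 16\,\Xi(t)^2\leq 16(t+1)^2q^{-t}$, and the statement follows.
\end{proof}

We now bring in $\Lambda$.

\begin{Proposition}\label{prop-psi}
There are a homomorphism $\delta:C\to\mathbb R$ and a measurable function $\psi$ on $\Omega_i$ such that $\psi-\varphi(o,\cdot)$ is bounded and, for every $\lambda\in\Lambda$ and almost every $\xi$,
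\[
\psi(x)=\psi(\lambda^{-1}x)+\chi(h(o,\lambda o;\xi))-\delta(\lambda).
\]
\end{Proposition}

\begin{proof}
Let $\vol_{z,x}$ be the left Haar measure on $R_x$ giving mass $q^{\varphi(z,x)}$ to $R_x\cap U_z$. By \eqref{eq-cocycle},
\begin{equation}\label{eq-vol}
\vol_{z,x}=q^{\chi(h(z,z';\xi))}\vol_{z',x}.
\end{equation}
By Lemma~\ref{lem-canonical}, conjugation by $g\in C$ sends $\vol_{z,x}$ to $q^{\delta(g,x)}\vol_{gz,gx}$ for some real number $\delta(g,x)$. By \eqref{eq-vol}, this number does not depend on $z$. Thus $\delta$ is a measurable cocycle, and it vanishes on $\Gamma$. It follows that $\delta(g,\cdot)$ is invariant under $\Gamma\cap g^{-1}\Gamma g$. By Theorem~\ref{thm-known}(3) it is essentially constant, and $\delta$ is a homomorphism.

Set $\psi(x)=\log\vol_{o,x}(R_x\cap U)$. This differs from $\varphi(o,x)$ by a bounded amount, as $U$ and $U_o$ are commensurable. For $\lambda\in\Lambda$ we have ${}^\lambda U=U$, so
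\[
\psi(\lambda^{-1}x)=\delta(\lambda)+\log\vol_{\lambda o,x}(R_x\cap U).
\]
The formula now follows from \eqref{eq-vol}.
\end{proof}

\subsection{Invariant measures}

\begin{Lemma}\label{lem-measure}
If $\Lambda$ preserves a probability measure on $\Omega_i$, then $\Lambda$ has bounded orbits in $X$.
\end{Lemma}

\begin{proof}
One of the indices $1$ and $r$ differs from $i$. After relabelling, we may therefore assume that $\Lambda$ preserves a probability measure $\eta$ on the space of vertices at infinity of type $\omega_1$. The link of a vertex $w$ is a projective geometry of dimension $r$, in which such a vertex at infinity $e$ determines a point $e_w$.

We claim that for each point $p$ at $o$, there are $\gamma\in\Gamma$ for which $(\gamma\eta)\{e:e_o=p\}$ is arbitrarily close to $1$. Define a random path as follows. Let $w_0=o$, and let $w_1$ be a uniformly chosen hyperplane at $o$. Let $w_{n+1}$ be uniform among the $q^r$ hyperplanes at $w_n$ that do not contain the point $w_{n-1}$.

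If $w_{n+1}$ does not contain $e_{w_n}$, then $e_{w_{n+1}}=w_n$. This is automatic when $e_{w_n}=w_{n-1}$, and otherwise has probability $1-1/q$. So for every $e$, the probability that $e_{w_n}\neq w_{n-1}$ is at most $q^{1-n}$.

Modulo $\Gamma$, the edges $(w_n,w_{n-1})$ form a finite Markov chain with a stationary measure of full support. This chain is irreducible. Indeed, any two points at a vertex are missed by a common hyperplane, so a function that is constant along transitions depends only on the first vertex, and is then constant. Hence, for infinitely many $n$, the edge $(w_n,w_{n-1})$ lies in the $\Gamma$-orbit of $(o,p)$ with probability bounded below. The claim follows from Fubini's theorem.

Averaging over $p$, we obtain a finite convex combination $\eta'$ of $\Gamma$-translates of $\eta$ under which $e_o$ is as close as we wish to being uniformly distributed. As $\Lambda$ is commensurated by $\Gamma$, a finite index subgroup $\Lambda'$ of $\Lambda$ preserves $\eta'$. Let $b_e$ be the Busemann function of $e$ vanishing at $o$. The convex function $b=\int b_e\,d\eta'(e)$ on $X$ is $\Lambda'$-invariant up to additive constants.

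The derivative of $b$ at $o$ is linear on each chamber containing $o$. In the direction of a subspace $Y$ of rank $k$ of the link, it is a positive multiple of $\frac k{r+1}-\eta'\{e:e_o\in Y\}$. For the uniform distribution, the second term equals $\frac{q^k-1}{q^{r+1}-1}<\frac k{r+1}$. So we can arrange that all these derivatives are positive. Then $o$ is the unique minimum of $b$, and $\Lambda'$ fixes $o$.
\end{proof}

\subsection{End of the proof}

\begin{Proposition}\label{prop-drift-zero}
If $\Lambda$ has unbounded orbits in $X$, then $c=0$.
\end{Proposition}

\begin{proof}
Suppose $c\neq 0$, and let $i$ and $\theta$ be as in Lemma~\ref{lem-wall}. Let $\pi$ be the Koopman representation of $\Lambda$ on $L^2(\Omega_i,\nu_o)$. If it had almost invariant unit vectors $u_n$, a weak limit of the measures $|u_n|^2\nu_o$ would contradict Lemma~\ref{lem-measure}. So there is a finitely supported symmetric probability measure $\mathbf p$ on $\Lambda$ with $\varrho:=\|\pi(\mathbf p)\|<1$. There is also $L>0$ such that $\beta_i(\sigma(o,\lambda o))\leq Ln$ on the support of $\mathbf p^{*n}$. Choose $\eps\in(0,\theta)$ so small that
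\begin{equation}\label{eq-eps}
q^{5\eps L/\theta}<\varrho^{-2},
\end{equation}
and take $a$, $\chi$, $\psi$ and $\delta$ as in \S\ref{subsec-modulus}. Fix $M$ with $\nu_o\{\psi<-M\}\leq 1/(2L_0)$. Below, implied constants do not depend on $n$.

By symmetry, the set $\{\delta\leq 0\}$ has $\mathbf p^{*n}$-measure at least $1/2$. On the support of $\mathbf p^{*n}$, the coweight $\sigma(o,\lambda o)$ takes $O(n^r)$ values. So for one of these values $\kappa$, the set
\[
\Sigma=\{\lambda\in\operatorname{supp}\mathbf p^{*n}:\ \delta(\lambda)\leq 0,\ \sigma(o,\lambda o)=\kappa\}
\]
satisfies $\mathbf p^{*n}(\Sigma)\gg n^{-r}$.

For $\lambda\in\Sigma$, let $Y_\lambda$ be the set of $x\in\Omega_i$ such that $\psi(\lambda^{-1}x)\geq-M$ and $x$ is a face of some $\xi$ with $o+_\xi\kappa=\lambda o$. By (B1) and (B2), these chambers $\xi$ form a set of $\nu_{\lambda o}$-measure at least $1/L_0$. Hence $\nu_{\lambda o}(Y_\lambda)\geq 1/(2L_0)$. Let $Y=\bigcup_{\lambda\in\Sigma}Y_\lambda$.

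On $Y_\lambda$ we have $d\nu_{\lambda o}/d\nu_o=q^{\beta_i(\kappa)}$. Since $\pi(\lambda)1=(d\nu_{\lambda o}/d\nu_o)^{1/2}$, it follows that
\[
\langle\pi(\lambda)1,1_Y\rangle\geq q^{-\beta_i(\kappa)/2}\,\nu_{\lambda o}(Y_\lambda)\gg q^{-\beta_i(\kappa)/2}.
\]
Therefore
\[
\varrho^n\,\nu_o(Y)^{1/2}\geq\langle\pi(\mathbf p)^n1,1_Y\rangle\gg n^{-r}q^{-\beta_i(\kappa)/2}.
\]
On the other hand, Proposition~\ref{prop-psi} and Lemma~\ref{lem-wall}(1) show that
\[
\psi\geq\chi(\kappa)-M\geq(\theta-\eps)\beta_i(\kappa)-M
\]
almost everywhere on $Y$. By Proposition~\ref{prop-tail},
\[
\nu_o(Y)\ll q^{-\beta_i(\kappa)(\theta-\eps)/(\theta+4\eps)}\leq q^{-\beta_i(\kappa)}\,q^{5\eps Ln/\theta}.
\]
Comparing the two bounds on $\nu_o(Y)$, we get $\varrho^{-2n}\ll n^{2r}q^{5\eps Ln/\theta}$ for all $n$. This contradicts \eqref{eq-eps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-comm}]
Suppose $\Lambda$ has unbounded orbits. By Propositions~\ref{prop-drift-zero} and~\ref{prop-zero}, $\Gamma$ normalizes a subgroup $\Lambda'$ of $C$ commensurable with $\Lambda$. Let $N=\Lambda'\cap\Gamma$. By Theorem~\ref{thm-known}(2), it is enough to show that $N$ is infinite.

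Assume that $N$ is finite, and let $\lambda\in\Lambda'$. For $\gamma\in\Gamma\cap\lambda\Gamma\lambda^{-1}$, the commutator $\lambda^{-1}\gamma\lambda\gamma^{-1}$ lies in both $\Gamma$ and $\Lambda'$, hence in $N$. So $\lambda$ has finitely many conjugates under $\Gamma\cap\lambda\Gamma\lambda^{-1}$, and centralizes a finite index subgroup of $\Gamma$. Then $\lambda$ has bounded displacement, and is trivial. Thus $\Lambda'$ is trivial, a contradiction.
\end{proof}

\section{Applications}\label{sec-appl}

\subsection{Lattices}

Theorem~\ref{thm-main} follows from Theorem~\ref{thm-comm} with $C=\Gamma$, since a subgroup of $\Gamma$ with bounded orbits is finite. For Corollary~\ref{cor-tdlc}, apply Theorem~\ref{thm-main} to the preimage of a compact open subgroup, and to a vertex stabilizer.

\subsection{Arithmetic groups over function fields}

\begin{proof}[Proof of Theorem~\ref{thm-arith}]
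Let $\Gamma_S$ be an $S$-arithmetic subgroup of $\bG(k)$, and $\Lambda$ an infinite commensurated subgroup of $\Gamma_S$. Let $S'$ be the set of $w\in S$ such that $\Lambda$ is unbounded in $\bG(k_w)$. Since $\Gamma_S$ is discrete in $\prod_{w\in S}\bG(k_w)$, we can pick $v\in S'$.

The group $\Gamma_v=\Gamma_S\cap\bG(\mathcal O_{\{v\}})$ is commensurated by $\Gamma_S$. Because $\bG$ is anisotropic, it is a cocompact lattice in $\bG(k_v)\cong\SL_n(D_v)$ \cite[I.3.2]{Margulis}. The map to $\PGL_n(D_v)$ has finite kernel, so Theorem~\ref{thm-comm} shows that $\Lambda\cap\Gamma_v$ has finite index in $\Gamma_v$.

Let $K$ and $H$ be the closures of $\Lambda\cap\Gamma_v$ and $\Lambda$ in $\prod_{w\in S\setminus\{v\}}\bG(k_w)$. The group $K$ is compact, and it is open by strong approximation \cite[II.6]{Margulis}. So $H=\Lambda K$, and $\Gamma_S\cap H=\Lambda(\Gamma_S\cap K)$. As $\Gamma_S\cap K$ is commensurable with $\Gamma_v$, the subgroup $\Lambda$ has finite index in $\Gamma_S\cap H$.

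Let $w\in S'\setminus\{v\}$. The projection of $H$ to $\bG(k_w)$ is open and unbounded, so it is all of $\bG(k_w)$ by a theorem of Tits \cite{Prasad}. Then $H\cap\bG(k_w)$ is an open normal subgroup of $\bG(k_w)$, and hence equals $\bG(k_w)$. Therefore $H$ is the product of $\prod_{w\in S'\setminus\{v\}}\bG(k_w)$ with a compact open subgroup of the remaining factors. This means that $\Gamma_S\cap H$ is $S'$-arithmetic, and so is $\Lambda$.
\end{proof}

\end{document}
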